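\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sign}{sign}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title{Murmurations of individual cusp forms}
\author{Claude}
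\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that murmurations occur without averaging over a family. For almost every Maass form of level $1$, the sum of its Hecke eigenvalues over the primes near a rational multiple of its conductor satisfies an asymptotic formula, with main term the root number times an explicit Euler product. We also prove a resonance of the kind predicted by Iwaniec, Luo and Sarnak, for almost all Maass forms of level $1$ and almost all weight $2$ newforms of prime level.
\end{abstract}

\maketitle

\section{Introduction}
He, Lee, Oliver and Pozdnyakov~\cite{HLOP} discovered an oscillating bias in the coefficients of elliptic curves, which they named murmurations. It is now understood as a correlation between root numbers and coefficients at primes comparable to the conductor~\cite{Sar23}. The correlation has been established for modular forms in the level, weight and depth aspects~\cite{Zub,BBLLD,depth}, for Maass forms by Booker, Lee, Lowry-Duda, Seymour-Howell and Zubrilina~\cite{Maass}, and for families on $\mathrm{GL}_n$ by Tomczak~\cite{Tom}. Each of these theorems evaluates an average over a complete family by a trace formula. As Lowry-Duda~\cite{LD} points out, that method cannot reach sparse subfamilies. It also leaves open whether the bias is strong enough to predict the sign of a single form, as has been attempted experimentally~\cite{Poz,Fricke}. Does the correlation belong to the family, or is it already present in the members?

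We show that it is present in almost every member. Let $\cF(R)$ be the set of Hecke--Maass cusp forms $f$ of level $1$ whose Laplace eigenvalue $\frac14+r_f^2$ satisfies $R<r_f\le2R$. There are $\asymp R^2$ such forms. Write $a_f(n)$ for the Hecke eigenvalues and $\epsilon_f$ for the root number, which equals the parity. Put $N_f=r_f^2/4\pi^2$. This is the analytic conductor of~\cite{Maass}, up to $O(1)$. For rational $y>0$ define
\begin{equation}\label{e:nu}
\nu_f(y)=\prod_p\nu_{f,p}(\operatorname{ord}_py),\qquad
\nu_{f,p}(v)=\begin{cases}
p^{v}\bigl(a_f(p^{-v})-a_f(p^{2-v})/p\bigr)&\text{if }v\le0,\\
-a_f(p)&\text{if }v=1,\\
p/(p-1)&\text{if }v=2,\\
0&\text{if }v\ge3.
\end{cases}
\end{equation}
For example, $\nu_f(1)=\prod_p(1-a_f(p^2)/p)$. The product converges by the prime number theorem for $L(s,\sym^2f)$. Throughout, $p$ denotes a prime.

\begin{theorem}\label{thm:main}
Fix $y\in\QQ_{>0}$ and $A,\delta>0$, and let $R^{-\frac23+\delta}\le\eta\le R^{-\frac16-\delta}$. Then all but $O(R^2(\log R)^{-A})$ of the forms $f\in\cF(R)$ satisfy
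\begin{equation}\label{e:main}
\sum_{|p/N_f-y|\le\eta}a_f(p)\log p=\epsilon_f\sqrt{N_f}\,\Bigl(\nu_f(y)+O\bigl((\log R)^{-A}\bigr)\Bigr).
\end{equation}
\end{theorem}

Square-root cancellation would give a sum of size $\sqrt{\eta N_f\log N_f}$, and the main term exceeds this by a power of $N_f$. For comparison, it is shown in~\cite{Maass}, under GRH, that the average of $\epsilon_fN^{-1/2}\sum_{p/N\in E}a_f(p)\log p$ over all forms of conductor near $N$ tends to $\nu(E)$. The measure $\nu$ has an atom of mass
\[
\frac1{\zeta(2)}\frac{\mu(q)^2}{\varphi(q)^2\sigma(q)}\Bigl(\frac qa\Bigr)^3
\]
at each reduced fraction $y=q^2/a^2$. Under the $p$-adic Plancherel measure, $a_f(p^k)$ has mean $p^{-k/2}$ for even $k$ and mean $0$ for odd $k$. Inserting these values in \eqref{e:nu} gives exactly the mass above, and gives $0$ when $y$ is not a square. So each atom of $\nu$ can be seen on a single form, and a single form has further atoms which disappear on averaging.

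Away from the atoms the bias oscillates, with a phase depending on $r_f$. It is detected by the kernel
\[
\cK_f(x)=4\cosh(\pi r_f)K_{2ir_f}(4\pi\sqrt x)\qquad(x>0),
\]
whose square has local mean about $(N_f-x)^{-1/2}$ for $x\le N_f/2$. The next theorem applies to arbitrary sets of primes, and to primes barely larger than $\sqrt{N_f}$.

\begin{theorem}\label{thm:wave}
For every $\delta>0$ there is $c>0$ with the following property. Let $R^{1+\delta}\le P\le R^2/250$, and let $\cP$ be a non-empty set of primes in $[P,2P]$. Then all but $O\bigl(R^{2+\delta/4}\sqrt{PR}/\#\cP\bigr)$ of the forms $f\in\cF(R)$ satisfy
\begin{equation}\label{e:wave}
\sum_{p\in\cP}a_f(p)\cK_f(p)=\epsilon_f\bigl(\nu_f(1)+O(R^{-c})\bigr)\sum_{p\in\cP}\frac1{\sqrt{N_f-p}}.
\end{equation}
\end{theorem}

If $\cP$ contains all primes in $[P,2P]$, the exceptional set is smaller than $\cF(R)$ by a power of $R$. For $P\asymp R^2$ it has size $O(R^{3/2+\eps})$. Hence in any set of at least $N^{3/4+\eps}$ Maass forms of conductor $\asymp N$, however it is chosen, almost all members exhibit the bias.

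The phenomenon also occurs in weight $2$. Let $\cH(R)$ be the set of newforms $f$ of weight $2$, trivial character and prime level $N_f\in(R,2R]$. There are $\asymp R^2/\log R$ of them. We normalize so that $|a_f(p)|\le2$, define $\nu_f$ by \eqref{e:nu}, and put $\cJ(x)=2\pi J_1(4\pi\sqrt x)$.

\begin{theorem}\label{thm:level}
Fix $y\in\QQ_{>0}$, $A>0$ and a real function $W\in C_c^\infty(0,\infty)$. Let $Y=(\log R)^B$, where $B$ is fixed and sufficiently large in terms of $A$. Then all but $O(R^2(\log R)^{-A})$ of the forms $f\in\cH(R)$ satisfy
\begin{equation}\label{e:level}
\sum_pa_f(p)\,\cJ\Bigl(\frac p{yN_f}\Bigr)W\Bigl(\frac p{yN_fY}\Bigr)\log p
=\epsilon_f\sqrt{N_fY}\biggl(\nu_f(y)\int_0^\infty\frac{W(u)}{\sqrt u}\,du+O\bigl((\log R)^{-A}\bigr)\biggr).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:sign}
Let $\Sigma_f$ be the left-hand side of \eqref{e:main}, \eqref{e:wave} or \eqref{e:level}, where $y=1$, $\cP$ is the set of all primes in $[P,2P]$, $W\ge0$ is non-zero and $B$ is large. Then, for a proportion of the forms in the relevant family tending to $1$ as $R\to\infty$,
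\[
\epsilon_f=\sign\bigl(3-a_f(2)^2\bigr)\cdot\sign\Sigma_f.
\]
\end{corollary}

The functional equation already determines $\epsilon_f$ from about $\sqrt{N_f}$ coefficients, so this is not a faster algorithm. It shows that, apart from a correction at $2$, a linear statistic of the $a_f(p)$ predicts the root number.

Iwaniec, Luo and Sarnak~\cite[Appendix C]{ILS} predicted that, for a fixed form, $\sum_{p\le x}a_f(p)e^{-4\pi i\sqrt p}\log p$ has a main term of order $x^{3/4}$. Zhao~\cite{Zhao} proved the upper bound $x^{5/6+\eps}$. Theorems~\ref{thm:wave} and~\ref{thm:level} establish this resonance for almost all forms when $x$ is tied to the conductor. We know of no earlier asymptotic formula of this type for cusp forms over $\QQ$, even under GRH. We do not settle the case of a fixed form. Also, the exceptional set in Theorem~\ref{thm:level} could contain every elliptic curve, so the conjecture of Sawin and Sutherland~\cite{SS} on murmurations of elliptic curves remains open.

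Our main terms come from applying Voronoi summation to a periodic model of the primes. This idea is due to Sawin and Sutherland~\cite{SS}, and Cowan~\cite{Cow} derives related predictions from the ratios conjectures. The new step is to show that the primes may be replaced by the model. We do so in mean square over the family, where the root number drops out. The usual spectral large sieve gives at best a bound as large as the main term, since it also applies to the model.

For Maass forms we prove a large sieve inequality (Proposition~\ref{prop:sieve}) in which only the major arcs can make so large a contribution. Its proof uses localized vectors, in the spirit of Bernstein--Reznikov~\cite{BR} and Nelson--Venkatesh~\cite{NV}. Related inequalities, proved with the Kuznetsov formula, are the twisted large sieves of Luo~\cite{Luo95} and Young~\cite{You13}, and Pascadi's large sieve for sequences with concentrated Fourier transform~\cite{Pas}. In weight $2$ we instead switch the level with the complementary divisor of the Kloosterman modulus, following Deshouillers--Iwaniec~\cite{DI} and Baluyot--Chandee--Li~\cite{BCL}.

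\section{Voronoi Summation}\label{sec:voronoi}

\subsection{Notation and standard estimates}
We take $R$ large and write $\cL=\log R$, $e(x)=e^{2\pi ix}$ and $\partial=x\frac d{dx}$. The Ramanujan sum is $c_q(n)$ and the divisor function is $\tau(n)$. We fix an even smooth function $\psi:\RR\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Implied constants may depend on the quantities fixed in the theorems, on $\eps$, and on orders of differentiation or decay.

All Satake parameters at $p$ have modulus at most $p^{7/64}$~\cite[Appendix 2]{Kim}. Put $L_f=L(1,\sym^2f)$. In both families,
\begin{equation}\label{e:Lf}
L_f\ll R^\eps\qquad\text{and}\qquad\sum_fL_f\ll R^2\cL^2.
\end{equation}
For $\cF(R)$ see \cite{Iwa,Luo99}. For $\cH(R)$, Deligne's bound gives $L_f\ll\cL^3$. Given numbers $X_f$ indexed by one of the families, let
\[
\cV(X_f)=\frac1{R^2}\sum_f\frac{|X_f|^2}{L_f}.
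\]
By Cauchy--Schwarz and \eqref{e:Lf}, the number of $f$ with $|X_f|>\cL^{-A}$ is $\ll R^2\cL^{A+1}\cV(X_f)^{1/2}$. Thus
\begin{equation}\label{e:cheb}
\cV(X_f)\ll\cL^{-4A-2}\quad\Longrightarrow\quad|X_f|\le\cL^{-A}\text{ for all but }O(R^2\cL^{-A})\text{ forms}.
\end{equation}
In both families, the spectral large sieve \cite[Theorem 2]{DI} gives
\begin{equation}\label{e:LS}
\cV\Bigl(\sum_{n\le R}b_na_f(n)\Bigr)\ll\cL\sum_{n\le R}|b_n|^2.
\end{equation}

\subsection{The Bessel kernel}
For $f\in\cF(R)$ put $a_f(-n)=\epsilon_fa_f(n)$, and extend $\cK_f$ to negative arguments by
\[
\cK_f(-x)=-\frac\pi{\cosh(\pi r_f)}\bigl(Y_{2ir_f}+Y_{-2ir_f}\bigr)(4\pi\sqrt x)\qquad(x>0).
\]

\begin{theorem}[{\cite[Theorem A.4]{KMV}}]\label{thm:voronoi}
Let $g\in C_c^\infty(0,\infty)$ and $\gcd(d,q)=1$. For $f\in\cF(R)$,
\[
\sum_{n\ge1}a_f(n)e\Bigl(\frac{dn}q\Bigr)g(n)=\frac{\epsilon_f}q\sum_{m\ne0}a_f(m)e\Bigl(\frac{\bar dm}q\Bigr)\int_0^\infty g(x)\cK_f\Bigl(\frac{mx}{q^2}\Bigr)dx.
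\]
For $f\in\cH(R)$ of level $N$ coprime to $q$, the left-hand side equals
\[
\frac{\epsilon_f}{q\sqrt N}\sum_{m\ge1}a_f(m)e\Bigl(-\frac{\overline{dN}m}q\Bigr)\int_0^\infty g(x)\cJ\Bigl(\frac{mx}{q^2N}\Bigr)dx.
\]
\end{theorem}

For $f\in\cF(R)$, the operator
\[
\cD_f=\frac{\partial^2+r_f^2}{4\pi^2x}=\frac{N_f}x+\frac1{4\pi^2x}\partial^2
\]
is symmetric with respect to $dx$. Bessel's equation says that
\begin{equation}\label{e:ode}
\cD_f\bigl(\cK_f(\kappa x)\bigr)=\kappa\,\cK_f(\kappa x)\qquad(\kappa\in\RR^\times,\ x>0).
\end{equation}

\begin{lemma}\label{lem:bessel}
Let $f\in\cF(R)$, and omit the subscript $f$.
\begin{enumerate}
\item[(a)] For $|x|\ge1$ we have $\cK(x)\ll R$.
\item[(b)] If $G\in C_c^\infty(0,\infty)$ and $G(x)=\int_\RR\check G(t)(x/N)^{it}dt$, then
\[
\int_0^\infty G(x)\cK(x)\frac{dx}{\sqrt x}=G(N)+O\Bigl(R^{-2}\int_\RR|\check G(t)|(1+|t|)^3dt\Bigr).
\]
\item[(c)] For $0<x\le N/2$ we have $\partial\cK(x)\ll R^{1/2}$ and
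\[
\cK(x)=\sqrt2\,(N-x)^{-1/4}\bigl(\cos\Theta(x)+O(R^{-1})\bigr),\qquad\text{where }\partial\Theta(x)=-2\pi\sqrt{N-x}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $x>0$ we have $\cK(x)=4\int_0^\infty\cos(4\pi\sqrt x\sinh u)\cos(2ru)\,du$, and $\cK(-x)$ is the same integral with $\cosh u$ in place of $\sinh u$. One integration by parts over $u\ge1$ gives (a).

For (b), we have
\[
\gamma(t):=\int_0^\infty\cK(x)x^{-\frac12+it}dx=\frac{\cosh\pi r}\pi(2\pi)^{-2it}\,\Gamma\bigl(\tfrac12+i(t+r)\bigr)\Gamma\bigl(\tfrac12+i(t-r)\bigr).
\]
Here $\gamma(0)=1$ and $|\gamma(t)|^2=\cosh^2\pi r/(\cosh^2\pi r+\sinh^2\pi t)\le1$. Stirling's formula gives $\gamma'/\gamma(t)=i\log N+O((1+t^2)/r^2)$ for $|t|\le r/2$. Hence $\gamma(t)N^{-it}=1+O((1+|t|)^3/r^2)$ for $|t|\le r^{2/3}$, and the same estimate is trivial for larger $|t|$. Now integrate against $\check G$.

The formula in (c) is Debye's asymptotic~\cite{Dun}, with $\Theta(x)=2r\operatorname{arccosh}\sqrt{N/x}-4\pi\sqrt{N-x}-\pi/4$. It gives $\cK\ll R^{-1/2}$, so $\partial^2\cK\ll R^{3/2}$ by \eqref{e:ode}. Landau's inequality between derivatives then bounds $\partial\cK$.
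\end{proof}

\subsection{The Euler product}
Voronoi summation will produce the truncated series
\[
\nu_f(y;Q)=y\sum_{\substack{q\le Q\\q^2/y\in\ZZ}}\frac{\mu(q)\,c_q(q^2/y)\,a_f(q^2/y)}{q\,\varphi(q)}.
\]

\begin{lemma}\label{lem:euler}
The following hold in both families.
\begin{enumerate}
\item[(a)] There is an absolute constant $\alpha>0$ such that, for all but $O(R)$ forms, $\nu_f(y;Q)=\nu_f(y)+O(R^\eps Q^{-\alpha})$ for $1\le Q\le R^{1/2}$.
\item[(b)] If $\cL^{4A+3}\le Q\le R^{1/3}$, then $\nu_f(y;Q)=\nu_f(y)+O(\cL^{-A})$ for all but $O(R^2\cL^{-A})$ forms.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z(s)$ be the complete series, with $q^{-s}$ in place of $q^{-1}$. It converges absolutely for $\Re s\ge\frac54$ and has an Euler product. Its factor at $p$ equals $\nu_{f,p}(\operatorname{ord}_py)$ at $s=1$, and is $1-a_f(p^2)p^{-s}$ if $\operatorname{ord}_py=0$. Since
\begin{equation}\label{e:local}
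\bigl(1-a_f(p^2)p^{-s}\bigr)L_p(s,\sym^2f)=1+O\bigl(p^{\frac7{32}-2\Re s}\bigr)\qquad(\Re s\ge\tfrac34),
\end{equation}
the function $Z(s)L(s,\sym^2f)$ is holomorphic and $O(1)$ for $\Re s\ge\frac34$. Abel's theorem gives $Z(1)=\nu_f(y)$.

The lifts $\sym^2f$ are cuspidal on $\mathrm{GL}_3$~\cite{GJ}, are distinct~\cite{Ram}, and have analytic conductor $O(R^2)$. By~\cite{TZ}, there is an absolute $C$ such that the cuspidal $L$-functions on $\mathrm{GL}_3/\QQ$ of analytic conductor at most $X$ have in total $O(X^{C(1-\sigma)})$ zeros with real part $\ge\sigma$ and height $\le X$. So if $\alpha\le\frac1{16}$ is small enough, then for all but $O(R)$ forms $L(s,\sym^2f)$ has no zero with $\Re s\ge1-4\alpha$, $|\Im s|\le2R$. For these forms, the Borel--Carath\'eodory and three circles theorems give $\log L(s,\sym^2f)=o(\cL)$, and so $Z(s)\ll R^\eps$, for $\Re s\ge1-\alpha$, $|\Im s|\le R$. We may assume $Q\in\frac12+\ZZ$. By Perron's formula,
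\[
\nu_f(y;Q)=\frac1{2\pi i}\int_{1/4-iR}^{1/4+iR}Z(1+s)Q^s\frac{ds}s+O(Q^{1/4}/R).
\]
Moving the contour to $\Re s=-\alpha$ proves (a).

By \eqref{e:LS}, $\cV\bigl(\nu_f(y;R^{1/3})-\nu_f(y;Q)\bigr)\ll\cL/Q$. So (b) follows from (a) and \eqref{e:cheb}.
\end{proof}

\section{Spectral Large Sieve}\label{sec:sieve}

In the following inequality the test function may depend on the form. It only has to be an approximate eigenfunction of $\cD_f$, with an eigenvalue independent of $f$. We write $\|u\|$ for the distance from a real number $u$ to $\ZZ$.

\begin{proposition}\label{prop:sieve}
Let $1\le Q\le T\le U/3$, $\kappa\in\RR$ and $\mathcal S\subset\cF(R)$. For each $f\in\mathcal S$ let $g_f\in C_c^\infty(0,\infty)$ satisfy
\[
\int_0^\infty\Bigl|\bigl(T(\cD_f-\kappa)\bigr)^j(U^{-1}\partial)^kg_f(x)\Bigr|^2dx\le X\qquad(j,k\in\{0,1\}).
\]
Let $(b_n)\in\ell^2(\ZZ)$ and $S(u)=\sum_nb_ne(nu)$. Then
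\[
\sum_{f\in\mathcal S}\frac1{L_f}\Bigl|\sum_{n\ge1}b_na_f(n)g_f(n)\Bigr|^2\ll XU\biggl(\frac1Q\sum_n|b_n|^2+\int_\frakM|S(u)|^2du\biggr),
\]
where $\frakM=\{u\in\RR/\ZZ:\|qu\|\le Q/(TU)\text{ for some }1\le q\le Q\}$.
\end{proposition}

\begin{proof}
Let $G=\mathrm{PSL}_2(\RR)$ and $\Gamma=\mathrm{PSL}_2(\ZZ)$. Let $E,H,F$ be the generators of the subgroups
\[
\mathbf n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad
\mathbf a(s)=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
\bar{\mathbf n}(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},
\]
and put $\Gamma_\infty=\mathbf n(\ZZ)$. The forms $f$ generate mutually orthogonal subrepresentations of $L^2(\Gamma\backslash G)$, and we use their Kirillov models (see \cite[\S2]{BH}). For $g\in C_c^\infty(0,\infty)$, let $\phi_{f,g}$ be the smooth vector whose Kirillov function is $\sqrt x\,g(x)$ for $x>0$ and $0$ for $x<0$. Then
\[
\phi_{f,g}(\mathbf n(u))=\sum_{n\ge1}a_f(n)g(n)e(nu),\qquad\|\phi_{f,g}\|_2^2\asymp L_f\int_0^\infty|g(x)|^2dx.
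\]
On Kirillov functions, $E$ acts by $2\pi ix$ and $H$ by $\partial$, while the Casimir element $H^2-H+EF$ acts by $-\frac14-r_f^2$. Solving for $F$ gives
\begin{equation}\label{e:lie}
H\phi_{f,g}=\phi_{f,(\partial+1/2)g},\qquad F\phi_{f,g}=2\pi i\,\phi_{f,\cD_fg}.
\end{equation}

For a smooth vector $\phi$, a Lie algebra element $Z$, $\xi\in\RR$ and $t_0>0$, differentiating $(1-t/t_0)e^{-i\xi t}\exp(tZ)\phi$ shows that
\[
\phi=\frac1{t_0}\int_0^{t_0}e^{-i\xi t}\exp(tZ)\Bigl[\phi-\Bigl(1-\frac t{t_0}\Bigr)t_0(Z-i\xi)\phi\Bigr]dt.
\]
Apply this to $\phi_{f,g_f}$ with $(Z,\xi,t_0)=(H,0,1/U)$. Then apply it to $\phi_{f,g_f}$ and $U^{-1}H\phi_{f,g_f}$ inside the integral, with $(Z,\xi,t_0)=(F,2\pi\kappa,T)$. The sum to be estimated is $\int_0^1S(-u)\phi_{f,g_f}(\mathbf n(u))\,du$, so
\[
\sum_nb_na_f(n)g_f(n)=\sum_{j,k\in\{0,1\}}\int_0^1\!\!\int_0^{1/U}\!\!\!\int_0^TS(-u)\,w_{jk}(s,z)\,\phi_f^{jk}\bigl(\mathbf n(u)\mathbf a(s)\bar{\mathbf n}(z)\bigr)\,dz\,ds\,du.
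\]
Here $\phi_f^{jk}=(T(F-2\pi i\kappa))^j(U^{-1}H)^k\phi_{f,g_f}$ satisfies $\|\phi_f^{jk}\|_2^2\ll XL_f$ by \eqref{e:lie}. The weights satisfy $|w_{jk}|\le U/T$ and do not depend on $f$.

In these coordinates Haar measure is $e^{-s}du\,ds\,dz$. Let $\mathcal B\subset\Gamma_\infty\backslash G$ be the region of integration. Fix $j,k$, and let $\Psi$ equal $e^s\overline{S(-u)w_{jk}(s,z)}$ on $\mathcal B$ and $0$ elsewhere. By unfolding, the $(j,k)$ term is $\langle\phi_f^{jk},\Phi\rangle$, where $\Phi(h)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\Psi(\gamma h)$. Bessel's inequality gives
\[
\sum_{f\in\mathcal S}L_f^{-1}|\langle\phi_f^{jk},\Phi\rangle|^2\ll X\|\Phi\|_2^2.
\]
Let $m(h)$ be the number of cosets $\gamma$ with $\gamma h\in\mathcal B$. By Cauchy--Schwarz and unfolding, $\|\Phi\|_2^2\le\int_{\mathcal B}m|\Psi|^2$.

Suppose that $h$ and $\gamma h$ lie in $\mathcal B$, with coordinates $(u,s,z)$ and $(u',s',z')$. Let $(c,d)$ be the bottom row of $\gamma$, with a suitable sign. Comparing bottom rows gives
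\[
cu+d=e^{(s-s')/2},\qquad c=e^{-(s+s')/2}(z'-z).
\]
Hence $|c|\le T$ and $|cu+d-1|\le1/U$. It follows that $m(h)\le2\Omega(u)$, where
\[
\Omega(u)=\#\{0\le c\le T:\|cu\|\le1/U\}.
\]
As $\Omega$ is even, $\|\Phi\|_2^2\ll\frac UT\int_0^1|S(u)|^2\Omega(u)\,du$.

We always have $\Omega\le2T$, so it remains to show that $\Omega\le2T/Q$ outside $\frakM$. The number $\Omega(u)$ counts the points of the unimodular lattice $\{(c,cu-d):c,d\in\ZZ\}$ in $[0,T]\times[-1/U,1/U]$. Any two of them have determinant at most $2T/U<1$ in absolute value, so they are proportional. The points are therefore $0,v,\dots,(\Omega(u)-1)v$ for some $v=(q,qu-d)$. If $\Omega(u)-1\ge T/Q$, then $1\le q\le Q$ and $|qu-d|\le Q/(TU)$, so $u\in\frakM$.
\end{proof}

\section{Circle Method}\label{sec:circle}

\subsection{Short intervals}
In this subsection $Q=\cL^{4A+5}$. Let $\varpi(n)$ equal $\log n$ if $n$ is prime and $0$ otherwise, and put
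\[
\varpi^\sharp(n)=\sum_{q\le Q}\frac{\mu(q)}{\varphi(q)}c_q(n),\qquad\varpi^\flat=\varpi-\varpi^\sharp.
\]
Restrict either function to an interval $[R^2/C,CR^2]$, with $C$ large in terms of $y$. By the orthogonality of Ramanujan sums, the resulting sequence $b_n$ satisfies
\begin{equation}\label{e:coeff}
b_n=0\text{ unless }n\asymp R^2,\qquad b_n\ll Q,\qquad\sum_n|b_n|^2\ll R^2\cL.
\end{equation}
The interval in \eqref{e:main} moves with $f$, so we need a maximal inequality.

\begin{lemma}\label{lem:maximal}
Let $b_n$ satisfy \eqref{e:coeff}. Let $y'\asymp1$, $Q\le T\le R^{2/3}$, $h=T^2/Q$ and $1\le\ell\le R^2$. Let $M_f$ be the maximum of $|\sum_{n\in J}b_na_f(n)|$ over intervals $J\subset\{x:|x/N_f-y'|\le1/T\}$ of length at most $\ell$. Then
\[
\cV(M_f)\ll\frac{R^2\cL^3}Q+\frac{\cL^2Q^7}{h^2}\max_{\substack{q\le Q\\\gcd(d,q)=1}}\int_\RR\Delta_{d/q}(x)^2dx,
\qquad\Delta_{d/q}(x)=\max_{J\subset(x,x+h]}\Bigl|\sum_{n\in J}b_ne\Bigl(\frac{dn}q\Bigr)\Bigr|,
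\]
where $J$ again runs over intervals. The second term may be omitted if $2\ell\le h/Q^5$.
\end{lemma}

\begin{proof}
By a block we mean a set $D=\ZZ\cap(2^ik,2^i(k+1)]$ with $1\le2^i\le2\ell$. Put $S_D(u)=\sum_{n\in D}b_ne(nu)$. Cover $(R,2R]$ by consecutive windows $(R_0,R_0+R/T]$, and set $x_0=y'R_0^2/4\pi^2$. For $r_f$ in one window, all the intervals defining $M_f$ lie in $I=\{x:|x/x_0-1|\le C/T\}$, for a suitable constant $C$. The integers in each such interval form a disjoint union of $O(\cL)$ blocks, so
\[
M_f^2\ll\cL\sum_{D\subset I}\Bigl|\sum_{n\in D}b_na_f(n)\Bigr|^2.
\]
Take $g(x)=\psi(T(x/x_0-1)/C)$, which equals $1$ on $I$. On its support, $\partial^kg\ll T^k$ and $N_f/x-1/y'\ll1/T$. Also $T^2/R^2\le1/T$. So Proposition~\ref{prop:sieve} applies to the forms in the window, with $g_f=g$, $\kappa=1/y'$, $U=3T$ and $X\ll R^2/T$. Each block lies in $O(1)$ of the intervals $I$. Summing over the windows gives
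\[
\cV(M_f)\ll\frac{\cL^2}Q\sum_n|b_n|^2+\cL\sum_D\int_\frakM|S_D(u)|^2du.
\]

The set $\frakM$ is covered by at most $Q^2$ arcs of radius $1/(3h)$, centred at reduced fractions $d/q$ with $q\le Q$. On one arc, the blocks with $\#D\le h/Q^5$ contribute
\[
\ll h^{-1}\sum_D(Q\,\#D)^2\ll R^2Q^{-3}
\]
to the last sum, where we count only blocks meeting the support of $b_n$. For the larger blocks, Gallagher's lemma \cite[Lemma 1]{Gal} bounds the integral over the arc by
\[
\ll\frac1{h^2}\int_\RR\Bigl|\sum_{n\in D\cap(x,x+h]}b_ne\Bigl(\frac{dn}q\Bigr)\Bigr|^2dx.
\]
A given interval $(x,x+h]$ meets $O(\cL Q^5)$ of these blocks, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:flat}
Under the hypotheses of Theorem~\ref{thm:main}, let $I_f=\{x:|x/N_f-y|\le\eta\}$. Then
\[
\cV\Bigl(\sum_{n\in I_f}\varpi^\flat(n)a_f(n)\Bigr)\ll R^2\cL^3/Q.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:maximal} with $y'=y$, $T=1/\eta$ and $\ell=R^2$. Put $h'=h/Q^{10}$, so that $R^{1/3+\delta}\le h'\le R^{4/3}$. By \cite[Theorem 1.1]{Kou} with Huxley's density exponent $12/5$, for every $K$ we have
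\[
\int_X^{2X}\sum_{q\le Q}\max_{\gcd(a,q)=1}\Bigl|\sum_{\substack{x<n\le x+h'\\n\equiv a\bmod q}}\varpi(n)-\frac{h'}{\varphi(q)}\Bigr|\,dx\ll\frac{h'X}{(\log X)^K}
\quad\text{if }Q^2X^{\frac16+\eps}\le h'\le X.
\]
Let $d/q$ be reduced, with $q\le Q$. Distinct fractions of this kind are $Q^{-2}$ apart, so summing geometric series gives $\sum_{x<n\le x+h'}\varpi^\sharp(n)e(dn/q)=h'\mu(q)/\varphi(q)+O(Q^3)$. Hence $\mathcal E(x)=|\sum_{x<n\le x+h'}\varpi^\flat(n)e(dn/q)|$ satisfies
\[
\int_{x\asymp R^2}\mathcal E(x)\,dx\ll h'R^2Q^{-9}.
\]
Averaging over translates gives $\Delta_{d/q}(x)\le\frac1{h'}\int_x^{x+h}\mathcal E(t)\,dt+O(Qh')$, so $\int\Delta_{d/q}\ll hR^2Q^{-9}$. Since $\Delta_{d/q}\ll Qh$, we obtain $\int\Delta_{d/q}^2\ll h^2R^2Q^{-8}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\ell=R^{4/3-\delta/4}$ and $T_1=R^2/\ell$. Choose a smooth function $g$ which equals $1$ on $I_f$, decreases to $0$ within distance $\ell$ on each side, and satisfies $\partial^kg\ll T_1^k$. By partial summation, the difference between $\sum_{n\in I_f}\varpi^\sharp(n)a_f(n)$ and
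\[
\Sigma^\sharp=\sum_n\varpi^\sharp(n)a_f(n)g(n)
\]
is bounded by the sum of two maxima $M_f$ as in Lemma~\ref{lem:maximal}, with $y'=y\pm\eta$ and $T=R^{2/3}$. Here $2\ell\le h/Q^5$, so $\cV(M_f)\ll R^2\cL^3/Q$. By Lemma~\ref{lem:flat} and \eqref{e:cheb}, the left-hand side of \eqref{e:main} is therefore $\Sigma^\sharp+O(R\cL^{-A})$ for all but $O(R^2\cL^{-A})$ forms.

Theorem~\ref{thm:voronoi} gives
\[
\Sigma^\sharp=\epsilon_f\sum_{q\le Q}\frac{\mu(q)}{q\varphi(q)}\sum_{m\ne0}c_q(m)a_f(m)\int_0^\infty g(x)\cK_f(\kappa x)\,dx,\qquad\kappa=\frac m{q^2}.
\]
Put $V(x)=N_f/x-\kappa$. If $V$ does not vanish on the support of $w\in C_c^\infty(0,\infty)$, then by \eqref{e:ode},
\[
\int_0^\infty w(x)\cK_f(\kappa x)\,dx=-\int_0^\infty\frac{\partial^2(w/V)(x)}{4\pi^2x}\,\cK_f(\kappa x)\,dx.
\]
Suppose that $w$ is supported on $x\asymp R^2$, that $\partial^kw\ll T_1^k$, and that $|V|\gg\lambda\eta$ on the support, where $\lambda\ge1$. As $T_1\ge1/\eta$, we have $\partial^k(1/V)\ll T_1^k/(\lambda\eta)$. So each use of the identity gains a factor $T_1^2/(R^2\lambda\eta)\le R^{-\delta/2}/\lambda$. By Lemma~\ref{lem:bessel}(a), the integral is $O((R\lambda)^{-10})$.

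If $\kappa\ne1/y$, then $|V|\gg|m|/Q^4\gg|m|\eta$ on the support of $g$. These terms contribute $O(1)$ to $\Sigma^\sharp$. If $\kappa=1/y$, put $g_0(x)=\psi(2(x/N_f-y)/\eta)$. Then $|V|\gg\eta$ on the support of $g-g_0$, so we may replace $g$ by $g_0$. Lemma~\ref{lem:bessel}(b) with $G(x)=\sqrt x\,g_0(yx)$ gives
\[
\int_0^\infty g_0(x)\cK_f(x/y)\,dx=y\sqrt{N_f}\,\bigl(1+O(\eta^{-3}R^{-2})\bigr),
\]
and $\eta^{-3}R^{-2}\le R^{-3\delta}$. Thus $\Sigma^\sharp=\epsilon_f\sqrt{N_f}\,(\nu_f(y;Q)+O(R^{-\delta}))$ for every $f$. Lemma~\ref{lem:euler}(b) completes the proof.
\end{proof}

\subsection{Arbitrary sets of primes}
Let $P$ be as in Theorem~\ref{thm:wave}, so that $3P\le N_f/2$, and put $T=P/R$. For $1\le V\le R$, call $g$ a \emph{$V$-packet} if
\[
g=W_0\cK_f+W_1R^{-1}\partial\cK_f,
\]
where $W_0,W_1$ are smooth, supported in $[P/2,3P]$, and satisfy $\partial^kW_i\ll V^k$ for all $k\ge0$. By Lemma~\ref{lem:bessel}(c), a packet is $O(R^{-1/2})$.

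\begin{lemma}\label{lem:packet}
If $g$ is a $V$-packet, then so are $R^{-1}\partial g$ and $\frac TV(\cD_f-1)g$.
\end{lemma}

\begin{proof}
Put $\omega=r_f^2-4\pi^2x$, so that $\partial^2\cK_f=-\omega\cK_f$ and $\partial^k\omega\ll R^2$. Then
\begin{align*}
\partial g&=(\partial W_0-R^{-1}\omega W_1)\cK_f+(RW_0+\partial W_1)R^{-1}\partial\cK_f,\\
4\pi^2x(\cD_f-1)g&=\bigl(\partial^2W_0+R^{-1}(4\pi^2xW_1-2\omega\,\partial W_1)\bigr)\cK_f+(2R\,\partial W_0+\partial^2W_1)R^{-1}\partial\cK_f.
\end{align*}
The first expression is $R$ times a $V$-packet, and the second is $RV$ times a $V$-packet. Since $x\asymp RT$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wave}]
Put $Q=T^{1/2}R^{-\delta/8}$, $U=R$ and $H_q=qP/T^{1/2}$. Define a function on $\RR/\ZZ$ by
\[
\chi(u)=\sum_{q\le Q}\ \sum_{\substack{d\in\ZZ\\\gcd(d,q)=1}}\psi\bigl(H_q(u-d/q)\bigr).
\]
The summands have disjoint supports, so $0\le\chi\le1$. Also $\chi=1$ on the set $\frakM$ of Proposition~\ref{prop:sieve}. Let $S(u)=\sum_{p\in\cP}e(pu)$, and let $b_n^\sharp$ and $b_n^\flat$ be the Fourier coefficients of $\chi S$ and $(1-\chi)S$. Fix a smooth $W$ which is supported in $[\frac12,3]$ and equals $1$ on $[1,2]$, and put $g_f(x)=W(x/P)\cK_f(x)$. The left-hand side of \eqref{e:wave} is $\Sigma^\sharp+\Sigma^\flat$, where
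\[
\Sigma^\sharp=\sum_nb_n^\sharp a_f(n)g_f(n),\qquad\Sigma^\flat=\sum_nb_n^\flat a_f(n)g_f(n).
\]

The function $g_f$ is a $1$-packet. By Lemma~\ref{lem:packet}, Proposition~\ref{prop:sieve} applies with $\kappa=1$ and $X\ll P/R$, and gives $\sum_fL_f^{-1}|\Sigma^\flat|^2\ll P\,\#\cP/Q$. Let $c\le\delta/20$. By \eqref{e:Lf}, we have $|\Sigma^\flat|\le R^{-1-c}\#\cP$ for all but $O(R^{2+\delta/4}\sqrt{PR}/\#\cP)$ forms.

Next, with $\widehat\psi(t)=\int\psi(u)e(-tu)\,du$, we have
\[
b_n^\sharp=\sum_{p\in\cP}\sum_{q\le Q}\frac{c_q(n-p)}{H_q}\,\widehat\psi\Bigl(\frac{n-p}{H_q}\Bigr).
\]
For each $p$ and $q$, open the Ramanujan sum and apply Theorem~\ref{thm:voronoi} to $g(x)=g_f(x)\widehat\psi((x-p)/H_q)$. This is a $V$-packet with $V=T^{1/2}/q$, and $R^{\delta/8}\le V\le R^{1/2}$. If $\kappa=m/q^2\ne1$, then \eqref{e:ode} and Lemmas~\ref{lem:packet} and~\ref{lem:bessel}(a) give, for every $k$,
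\[
\int_0^\infty g(x)\cK_f(\kappa x)\,dx=\int_0^\infty\frac{(\cD_f-1)^kg(x)}{(\kappa-1)^k}\cK_f(\kappa x)\,dx
\ll PR\Bigl(\frac V{T|\kappa-1|}\Bigr)^k\le\frac{PR}{(R^{\delta/8}|m-q^2|)^k}.
\]
So only $m=q^2$ matters. For this term $e(\bar dm/q)=1$, and the sum over $d$ is $c_q(p)=\mu(q)$. Therefore
\[
\Sigma^\sharp=\epsilon_f\sum_{p\in\cP}\sum_{q\le Q}\frac{\mu(q)a_f(q^2)}q\int_0^\infty W\Bigl(\frac xP\Bigr)\cK_f(x)^2\,\widehat\psi\Bigl(\frac{x-p}{H_q}\Bigr)\frac{dx}{H_q}+O(R^{-10}).
\]

By Lemma~\ref{lem:bessel}(c), $\cK_f(x)^2=(N_f-x)^{-1/2}(1+\cos2\Theta(x)+O(R^{-1}))$. The function $\widehat\psi$ has integral $1$, and its higher moments vanish. So by Taylor's theorem the first term contributes $(N_f-p)^{-1/2}+O(R^{-1}V^{-k})$ to the integral, for every $k$. Since $|\Theta'|\asymp R/P$, one integration by parts shows that the cosine contributes $O(V/R^2)$. Hence the integral is $(N_f-p)^{-1/2}(1+O(R^{-1/2}))$. As $\sum_{q\le Q}|a_f(q^2)|/q\ll Q^{1/4}\le R^{1/8}$, we obtain
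\[
\Sigma^\sharp=\epsilon_f\bigl(\nu_f(1;Q)+O(R^{-3/8})\bigr)\sum_{p\in\cP}(N_f-p)^{-1/2}.
\]
Finally $R^{3\delta/8}\le Q\le R^{1/2}$, so Lemma~\ref{lem:euler}(a) gives \eqref{e:wave} if $c$ is small enough. Its $O(R)$ exceptional forms are absorbed by the stated bound.
\end{proof}

\section{Level Averaging}\label{sec:level}

We turn to the family $\cH(R)$. Put $P=RY$, $D=R^{1/10}$ and
\[
g_N(x)=\cJ\Bigl(\frac x{yN}\Bigr)W\Bigl(\frac x{yNY}\Bigr).
\]
Split the von Mangoldt function as $\Lambda=\Lambda^\sharp+\Lambda^\flat$, where
\[
\Lambda^\sharp(n)=-\sum_{m\mid n}\mu(m)(\log m)\psi(m/D),\qquad
\Lambda^\flat(n)=-\sum_{m\mid n}\mu(m)(\log m)\bigl(1-\psi(m/D)\bigr).
\]
Both functions are bounded by $\tau(n)\log n$. Let $\Sigma_f^\sharp$ and $\Sigma_f^\flat$ be their sums against $a_f(n)g_{N_f}(n)$. Since $g_N\ll Y^{-1/4}$, Deligne's bound for the prime powers shows that the left-hand side of \eqref{e:level} equals
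\begin{equation}\label{e:split}
\Sigma_f^\sharp+\Sigma_f^\flat+O(P^{1/2}Y^{-1/4}).
\end{equation}

\subsection{The main term}

\begin{lemma}\label{lem:levelsharp}
With $Q=Y^{1/6}$, we have
\[
\Sigma_f^\sharp=\epsilon_f\sqrt{N_fY}\Bigl(\nu_f(y;Q)\int_0^\infty\frac{W(u)}{\sqrt u}\,du+X_f\Bigr),\qquad\cV(X_f)\ll\cL^{11}Y^{-1/12}.
\]
\end{lemma}

\begin{proof}
We have $\Lambda^\sharp(n)=\sum_{q\le2D}\xi_qc_q(n)$, where
\[
\xi_q=-\sum_{m\equiv0\bmod q}\frac{\mu(m)\log m}m\,\psi(m/D)\ll\frac{\cL^2}q.
\]
For $q\le Q$, the prime number theorem gives $\xi_q=\mu(q)/\varphi(q)+O(Y^{-1})$. Every $q\le2D$ is coprime to $N_f$, so Theorem~\ref{thm:voronoi} gives
\[
\frac{\epsilon_f\Sigma_f^\sharp}{\sqrt{N_fY}}=y\sum_{q\le2D}\frac{\xi_q}q\sum_{m\ge1}c_q(m)a_f(m)\,h\Bigl(\frac{ym}{q^2}\Bigr),\qquad
h(\kappa)=\frac1{\sqrt Y}\int_0^\infty W\Bigl(\frac uY\Bigr)\cJ(u)\cJ(\kappa u)\,du.
\]
The Hankel expansion of $\cJ(u)$ begins with $\sqrt2\,u^{-1/4}\cos(4\pi\sqrt u-3\pi/4)$. Inserting it and integrating by parts, we find
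\[
h(1)=\int_0^\infty\frac{W(u)}{\sqrt u}\,du+O(Y^{-1/2}),\qquad h(\kappa)\ll\bigl(1+\sqrt Y|\kappa-1|\bigr)^{-k}\quad\text{for every }k.
\]
(For $\kappa<\frac12$, use $J_1(z)=\frac1{2\pi}\int_0^{2\pi}e^{i(z\sin t-t)}dt$ for the factor $\cJ(\kappa u)$.) If $q\le Q$ and $ym\ne q^2$, then $\sqrt Y|ym/q^2-1|\ge Y^{1/6}|ym-q^2|$. So the terms with $q\le Q$ give the stated main term, with error $O(\cL^3Y^{-1/2})$.

Now take $K<q\le2K$ with $Q\le K\le2D$, and write the contribution as $\sum_m\beta_ma_f(m)$. The $\beta_m$ do not depend on $f$, and the terms $m>R$ contribute $O(R^{-1})$. From $|c_q(m)|\le\sum_{d\mid\gcd(q,m)}d$ we get
\begin{gather*}
\beta_m\ll\frac{\cL^2\tau(m)}K\Bigl(1+\frac m{K^2}\Bigr)^{-2},\\
\sum_m|\beta_m|\ll\frac{\cL^2}{K^2}\sum_{q\le2K}\sum_{d\mid q}d\Bigl(1+\frac{K^2}{d\sqrt Y}\Bigr)\ll\cL^3\Bigl(1+\frac K{\sqrt Y}\Bigr).
\end{gather*}
The first bound gives $\sum|\beta_m|^3\ll\cL^{13}/K$. By Cauchy--Schwarz,
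\[
\sum_m|\beta_m|^2\ll\cL^8\bigl(K^{-1}+Y^{-1/2}\bigr)^{1/2}\ll\cL^8Y^{-1/12}.
\]
Apply \eqref{e:LS} to each of the $O(\cL)$ dyadic ranges.
\end{proof}

\subsection{The remainder}
Let $c\ge1$. Let $\pi$ be a holomorphic, Maass or Eisenstein newform with trivial character and level dividing $c$. Write $t_\pi$ for its weight or spectral parameter, and $\lambda_\pi$ for its Hecke eigenvalues, extended by $0$ to non-integers. In the Eisenstein case $L(s,\pi)=L(s+it_\pi,\chi)L(s-it_\pi,\bar\chi)$ for a Dirichlet character $\chi$.

\begin{lemma}\label{lem:SW}
Fix $w\in C_c^\infty(0,\infty)$. Let $d\mid c$, $t\in\RR$ and $\mathfrak C=c(1+|t_\pi|)(1+|t|)$. There is an absolute constant $C$ such that, for every $K>0$,
\[
\sum_n\Lambda^\flat(n)\lambda_\pi(n/d)\,n^{it}w(n/P)\ll_K\mathfrak C^CP\cL^{-K}.
\]
\end{lemma}

\begin{proof}
Rankin--Selberg theory gives $\sum_{n\le x}|\lambda_\pi(n)|^2\ll\mathfrak C^{O(1)}x(\log2x)^3$, so the sum is $\ll\mathfrak C^{O(1)}P\cL^4$. We may therefore assume that $\mathfrak C\le\cL^{K+4}$. For the rest of the proof, exponents $O(1)$ may depend on $K$.

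The sum equals $-\sum_{l\ll P/D}\sum_m\mu(m)\lambda_\pi(ml/d)w_l(m)$, where
\[
w_l(x)=(\log x)\bigl(1-\psi(x/D)\bigr)(xl)^{it}w(xl/P).
\]
For $\frac34\le\Re s\le2$, the Mellin transform of $w_l$ is $\ll_k(P/l)^{\Re s}\cL\,(\mathfrak C/|s|)^k$ for every $k\ge0$. Writing $v=\operatorname{ord}_p(l/d)$, we have
\[
\sum_m\frac{\mu(m)\lambda_\pi(ml/d)}{m^s}=\prod_p\bigl(\lambda_\pi(p^v)-\lambda_\pi(p^{v+1})p^{-s}\bigr)=:\frac{G_l(s)}{L(s,\pi)}.
\]
For $\Re s\ge\frac34$, the factor of $G_l$ at $p$ is $1+O(p^{-3/2})$ if $p\nmid dl$. It is $O(1+|\lambda_\pi(p)|)$ if $p^2\nmid l$, and it is always $O(p^{\operatorname{ord}_p(l)/4})$. Hence
\[
\sum_{l\le P}\frac1l\sup_{\Re s\ge3/4}|G_l(s)|\ll d^{O(1)}\prod_{p\le P}\Bigl(1+\frac{1+|\lambda_\pi(p)|^2}p\Bigr)^{O(1)}\ll\cL^{O(1)},
\]
where the last step uses $\sum_n|\lambda_\pi(n)|^2n^{-1-1/\cL}\ll\cL^{O(1)}$.

The function $L(s,\pi)$ has no zeros with $\Re s\ge1-\cL^{-1/4}$ and $|\Im s|\le2\cL^{K+5}$. This follows from the classical zero-free region \cite[Ch.~5]{IK}, together with Siegel's theorem in the Eisenstein case and the absence of exceptional zeros~\cite{HR} in the cuspidal case. Integrating the partial fraction expansion of $L'/L$ then gives $1/L(s,\pi)\ll\cL^{O(1)}$ for $\Re s\ge1-\cL^{-1/2}$, $|\Im s|\le\cL^{K+5}$. The same bound holds on the whole line $\Re s=1+1/\cL$, by absolute convergence.

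Apply Mellin inversion on that line, and move the segment $|\Im s|\le\cL^{K+5}$ to $\Re s=1-\cL^{-1/2}$. On the new segment we gain a factor $D^{-1/\sqrt\cL}=\exp(-\sqrt\cL/10)$. On the rest of the contour we gain any power of $\cL$, since $\mathfrak C/|s|\le1/\cL$. Summing over $l$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:levelflat}
We have $\cV(\Sigma_f^\flat)\ll P\cL^5Y^{-1/2}$.
\end{lemma}

\begin{proof}
Fix a non-zero smooth function $\psi_0\ge0$ supported in $[1,2]$. For any integer $N\asymp R$, prime or not, put $b_n=\Lambda^\flat(n)g_N(n)$. For $z=u+iv$ in the upper half-plane, let
\[
\Psi(z)=\sum_n\frac{b_n}{\sqrt n}\psi_0(nv)e(nu),\qquad
\Phi_N(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(N)}\frac{k\bar z+d}{kz+d}\,\Psi(\gamma z),
\]
where $(k,d)$ is the bottom row of $\gamma$ and matrices are taken up to sign. For $f$ of level $N$, unfolding shows that $\langle vf,\Phi_N\rangle$ is a fixed positive multiple of $\Sigma_f^\flat$. Also $\|vf\|_2^2\asymp NL_f$, with respect to $v^{-2}du\,dv$. Let $w_0\ge0$ be a fixed function in $C_c^\infty(0,\infty)$ which equals $1$ on $[1,2]$. By Bessel's inequality and positivity,
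\begin{equation}\label{e:bessel}
\cV(\Sigma_f^\flat)\ll\frac1R\sum_{N\ge1}w_0(N/R)\,\|\Phi_N\|_2^2.
\end{equation}
Unfolding again and using the double coset decomposition, we get
\[
\|\Phi_N\|_2^2=\sum_nb_n^2\int_0^\infty\psi_0(v)^2\frac{dv}{v^2}+\sum_{\substack{k\ge1\\N\mid k}}\sum_{m,n}\frac{b_mb_n}{\sqrt{mn}}S(m,n;k)\,I\Bigl(\frac{mn}{k^2}\Bigr),
\]
where $S(m,n;k)$ is the Kloosterman sum and
\[
I(\xi)=\iint\frac{\bar z}z\,\psi_0(v)\,\psi_0\Bigl(\frac{\xi v}{|z|^2}\Bigr)e\Bigl(-u-\frac{\xi u}{|z|^2}\Bigr)\frac{du\,dv}{v^2}.
\]
The function $I$ is smooth and vanishes for $\xi<1$, and each of its derivatives is $O(\sqrt\xi)$. The diagonal term is $\ll P\cL^5Y^{-1/2}$, as required.

In the other terms write $k=cN$, so that $c\ll Y$. For fixed $c$, the sum over $N$ in \eqref{e:bessel} becomes
\[
\mathcal O_c=\sum_{m,n}\Lambda^\flat(m)\Lambda^\flat(n)\sum_{k\equiv0\bmod c}\frac{S(m,n;k)}k\,G,\qquad
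G=\frac k{\sqrt{mn}}\,I\Bigl(\frac{mn}{k^2}\Bigr)w_0\Bigl(\frac k{cR}\Bigr)g_{k/c}(m)g_{k/c}(n).
\]
It suffices to show that $\mathcal O_c\ll P^2\cL^{-K}$ for every $K$. Regard $G$ as a function of $\log m$, $\log n$ and $\log x$, where $x=4\pi\sqrt{mn}/k$. It is supported on $m,n\asymp P$ and $x\asymp Y/c$, and its derivatives of order $j$ are $\ll Y^{O(j+1)}$. By Fourier inversion in the first two variables,
\[
G=w(m/P)w(n/P)\iint m^{it_1}n^{it_2}\phi_{t_1,t_2}(x)\,dt_1\,dt_2
\]
for a fixed real $w\in C_c^\infty(0,\infty)$. Here $\phi_{t_1,t_2}$ is supported on $x\asymp Y/c$, and $\partial^j\phi_{t_1,t_2}\ll Y^{O(j+l+1)}(1+|t_1|+|t_2|)^{-l}$ for all $j,l\ge0$.

We now apply the Kuznetsov formula of level $c$ \cite[Theorem 1]{DI}:
\[
\sum_{k\equiv0\bmod c}\frac{S(m,n;k)}k\,\phi\Bigl(\frac{4\pi\sqrt{mn}}k\Bigr)=\int\widetilde\phi(\rho)\,\overline{\rho(m)}\rho(n)\,d\rho.
\]
The integral stands for the sum over orthonormal bases of holomorphic and Maass cusp forms together with the integral over the Eisenstein spectrum. The $\rho(n)$ are normalized Fourier coefficients, and $\widetilde\phi$ is the usual Bessel transform. We use the bases built from newforms in \cite[\S5]{BM} and \cite[\S8]{You19}. Each $\rho$ then comes from a newform $\pi$ of level dividing $c$, and
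\[
\rho(n)=\sum_{d\mid c}x_\rho(d)\lambda_\pi(n/d),\qquad x_\rho(d)\ll\bigl(c(1+|t_\pi|)\bigr)^{O(1)},
\]
where for cusp forms the bound uses~\cite{HL}. The part of the spectrum with $|t_\pi|\le Z$ has measure $\ll(cZ)^{O(1)}$ for $Z\ge1$. Repeated integration by parts (see \cite[Lemma 1]{BHM}) gives
\[
\widetilde\phi_{t_1,t_2}(\rho)\ll Y^{O(l+1)}\bigl((1+|t_\pi|)(1+|t_1|+|t_2|)\bigr)^{-l}
\]
for every $l\ge0$, including on the exceptional spectrum. Apply Lemma~\ref{lem:SW} to the sums over $m$ and $n$, and take for $l$ a large absolute constant. We obtain $\mathcal O_c\ll_KY^{O(1)}P^2\cL^{-2K}$, where the exponent of $Y$ is absolute. Since $Y=\cL^B$ and $K$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
Take $B\ge12(4A+13)$. By Lemmas~\ref{lem:levelsharp} and~\ref{lem:levelflat} and \eqref{e:cheb}, both $X_f$ and $\Sigma_f^\flat/\sqrt P$ are $O(\cL^{-A})$ for all but $O(R^2\cL^{-A})$ forms. Lemma~\ref{lem:euler}(b) allows us to replace $\nu_f(y;Y^{1/6})$ by $\nu_f(y)$. The theorem now follows from \eqref{e:split}.
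\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sign}]
By the Hecke relations,
\[
\nu_f(1)=\frac{(3-a_f(2)^2)(4-a_f(3)^2)}6\prod_{p\ge5}\Bigl(1-\frac{a_f(p^2)}p\Bigr).
\]
For $p\ge5$ we have $|a_f(p^2)|\le1+p^{7/32}+p^{-7/32}<0.7p$. By \eqref{e:local}, the last product is therefore positive and $\asymp1/L_f$. By \eqref{e:Lf}, $L_f\le\cL^4$ for almost all forms. In both families, $a_f(2)$ and $a_f(3)$ each equidistribute with respect to a measure on $[-2,2]$ without atoms~\cite{Sar87,Ser}. So almost all forms satisfy $|3-a_f(2)^2|\ge\cL^{-1}$ and $4-a_f(3)^2\ge\cL^{-1}$. For these forms, $|\nu_f(1)|\gg\cL^{-6}$ and $\nu_f(1)$ has the sign of $3-a_f(2)^2$. Now apply Theorem~\ref{thm:wave}, or Theorem~\ref{thm:main} or~\ref{thm:level} with $A=7$.
\end{proof}

\end{document}
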